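# Freidlin–Wentzell theory for differential equations driven by fractional Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time small-noise behaviour of $dX=b(X)\,dt+\varepsilon\sigma(X)\,d\mathbf B$, where $\mathbf B$ is the fractional Brownian rough path. The results cover every Hurst index $H>1/4$, and every $H\in(0,1)$ for additive noise. We prove a large deviation principle for stationary solutions with several attractors, the Arrhenius law for exit times, and concentration of the exit location. We also prove that the escape time from a linearly stable equilibrium is asymptotically exponential, despite the long memory of the noise. The barriers are given by a nonlocal variational problem on the whole time axis. The classical recipe, which minimises the finite-horizon rate function over the horizon, can give the wrong answer.

## 1. Introduction and results

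Let $B$ be a $d$-dimensional fractional Brownian motion and $\mathbf B$ its Coutin–Qian rough path [CQ]. Consider
$$dX_t=b(X_t)\,dt+\varepsilon\,\sigma(X_t)\,d\mathbf B_t,\qquad X_t\in\mathbb R^n. \tag{1}$$

### 1.1 Previous results

For $H=1/2$, the large deviation principle (LDP) on a bounded time interval is the first step of Freidlin–Wentzell theory [FW]. The theory goes on to determine when and where $X$ leaves a well, and where its stationary law concentrates. Day [Day] proved that the exit time is asymptotically exponential. These long-time results rest on the Markov property.

For $H\ne1/2$ the first step is known. Following Ledoux, Qian and Zhang [LQZ], Millet and Sanz-Solé [MS] proved the LDP for $\varepsilon\mathbf B$, and hence for (1), on a bounded interval. Later work treats general Gaussian rough paths [FV], Laplace asymptotics [In], weak convergence methods [BS] and slow–fast systems [GG], all on bounded intervals.

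The following is known on long time scales.

- Ergodicity at fixed $\varepsilon$ was established in [Ha, HP, DPT]. Gaussian-type bounds on the stationary density for additive noise are in [LPS].
- Upper bounds on the probability of leaving a neighbourhood of a stable slow manifold are in [EKN].
- Scalar linear equations fall under the extreme value theory of Gaussian processes [LLR].
- Exit asymptotics are known for delay equations with Brownian noise, whose memory is finite [Li].
- An exponential escape law under fractional noise was observed numerically in [SGCSM].

To my knowledge, none of the three theorems below was known for nonlinear equations with $H\neq1/2$, even for a one-dimensional double well with additive noise.

### 1.2 Setting

We realise $B$ from a two-sided Brownian motion $w$:
$$B_t=c_H\int_{\mathbb R}\big[(t-r)_+^{H-1/2}-(-r)_+^{H-1/2}\big]\,dw_r .$$
Driving paths are considered modulo constants. The completed $\sigma$-field generated by the increments of $w$ before time $t$ is $\mathcal F_t$. For $u\in L^2(\mathbb R;\mathbb R^d)$, let $\mathcal Iu$ be the same integral with $u(r)\,dr$ in place of $dw_r$. The Cameron–Martin space of $B$ is $\mathcal H=\mathcal IL^2$. For $h=\mathcal Iu$,
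$$\|h\|^2:=\|u\|_2^2=C_H\int_{\mathbb R}|\xi|^{2H-1}\,\big|\widehat{\dot h}(\xi)\big|^2\,d\xi .$$

Let $\Phi_t$ be the flow of $b$. A *$\theta$-chain* is a sequence $x_0,\dots,x_m$, $m\ge1$, with $|x_{k+1}-\Phi_1x_k|\le\theta$ for all $k$. A point is *chain recurrent* if for every $\theta>0$ some $\theta$-chain starts and ends at it. We assume throughout:

**(A0)** Either $H\in(1/4,1)$, or $H\in(0,1)$ and $\sigma$ is constant.

**(A1)** The coefficients are smooth, with bounded derivatives of all orders $\ge1$. The matrix $\sigma$ is bounded, $\sigma\sigma^{\mathsf T}\ge c\,\mathrm{Id}$, and $\langle b(x),x\rangle\le C-c|x|^2$, for some $c>0$.

**(A2)** All chain recurrent points lie in a union of disjoint compact invariant sets $K_1,\dots,K_N$. Each $K_i$ is the $\omega$-limit set, under the flow, of one of its points.

Assumption (A2) covers gradient flows with finitely many critical points, Morse–Smale flows, and Axiom A flows without cycles.

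A **trajectory** is a pair $(\varphi,h)$, where $h\in\mathcal H$ and $\varphi:\mathbb R\to\mathbb R^n$ is a bounded solution of $d\varphi=b(\varphi)\,dt+\sigma(\varphi)\,dh$. By Lemma 3 below, $\varphi(t)$ approaches one set $K_i$ as $t\to-\infty$ and one set $K_j$ as $t\to+\infty$. We say that it goes *from $K_i$ to $K_j$*. Define
$$V_i(x)=\inf\{\tfrac12\|h\|^2:\ (\varphi,h)\text{ is a trajectory from }K_i,\ \varphi(0)=x\},$$
$$V_{ij}=\inf\{\tfrac12\|h\|^2:\ (\varphi,h)\text{ is a trajectory from }K_i\text{ to }K_j\}.$$
Let $\mathcal T_i$ be the set of spanning trees on $\{1,\dots,N\}$ directed towards $i$, and put
$$\widetilde W_i=\min_{g\in\mathcal T_i}\sum_{(k\to l)\in g}V_{kl},\qquad W_i=\widetilde W_i-\min_j\widetilde W_j .$$

### 1.3 Results

A *stationary solution* is a solution of (1) on $\mathbb R$ with two properties. The joint law of $X$ and the increments of $w$ is shift invariant. For each $t$, the increments of $w$ after $t$ are independent of $\sigma(X_s:s\le t)\vee\mathcal F_t$. Stationary solutions exist by (3) below and the Krylov–Bogoliubov argument. We do not need uniqueness.

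**Theorem 1 (stationary solutions).** *Let $X^\varepsilon$ be any stationary solutions. Then $(X^\varepsilon,\varepsilon\mathbf B)$ satisfies an LDP with speed $\varepsilon^{-2}$, in the locally uniform and local $p$-variation topologies on the whole line ($p$ is fixed in Section 2). The good rate function is*
$$J(\varphi,h)=W_i+\tfrac12\|h\|^2\quad\text{if }(\varphi,h)\text{ is a trajectory from }K_i,$$
*and $+\infty$ otherwise. In particular, $X^\varepsilon_0$ satisfies an LDP with good rate function*
$$W(x)=\min_i\,[W_i+V_i(x)].$$

For the exit problem we also assume:

**(D)** $D$ is a bounded open set with $\partial D=\partial\overline D$, and $K_1\subset D$ is asymptotically stable. The points whose forward orbit converges to $K_1$ or leaves $\overline D$ are dense in $\overline D$.

The density condition holds if $D$ lies in the basin of $K_1$, and the boundary may be characteristic. For a Morse–Smale flow it holds whenever $\overline D$ meets no other attractor. So $D$ may contain saddles, and Kramers' problem of transitions between wells is included.

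Let $X_0=x$ be a point whose forward orbit stays in $D$ and converges to $K_1$. Put
$$\tau=\inf\{t\ge0:X_t\notin D\},\qquad V_D=\min_{\partial D}V_1 .$$

**Theorem 2 (Arrhenius law and exit location).** *Under (D), we have $0<V_D<\infty$, and as $\varepsilon\to0$,*
$$\varepsilon^2\log\tau\to V_D\ \text{ in probability},\qquad \varepsilon^2\log\mathbb E\tau\to V_D .$$
*Moreover, $\mathbb P(X_\tau\in F)\to0$ for every closed $F\subset\partial D$ with $\min_FV_1>V_D$.*

**Theorem 3 (exponential law).** *Assume in addition that $K_1=\{a\}$ and that all eigenvalues of $Db(a)$ have negative real part. Then $\mathbb P(\tau>t\,\mathbb E\tau)\to e^{-t}$ for every $t\ge0$.*

Section 7 gives two consequences with no Brownian counterpart. We do not compute the subexponential prefactor of $\mathbb E\tau$.

### 1.4 Method

Two ingredients replace the Markov property. Borell's inequality shows that, over an exponentially long window, the noise is a Cameron–Martin path plus a remainder that is small on every unit interval. A compactness argument (Lemma 4) shows that such a remainder lowers the cost of a transition only slightly, however long the window is.

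Several ideas are borrowed.

- The isoperimetric approach to large deviations is in [Le]. Its combination with rough path translation is in [FO, CLL].
- Lemma 4 is modelled on concentration-compactness and on broken trajectories in Morse theory.
- Identifying subsequential rate functions of invariant measures follows [BoS, Pu].
- Splitting fractional noise into past and innovation, and coupling by a shift, follow [Ha].

## 2. Preliminaries

Fix $p$ slightly larger than $1/H$, with $p<2$ if $H>1/2$. Fix $q\in(1,2)$ with $1/(H+\frac12)<q\le p$ and $1/p+1/q>1$. If $\sigma$ is constant and $H\le1/4$, drop the last condition and read "rough path" as "path". The rough path facts below are then elementary. Write $\sigma^+=\sigma^{\mathsf T}(\sigma\sigma^{\mathsf T})^{-1}$.

### 2.1 The Cameron–Martin space

**(P1) Cut-offs.** For an interval $\Lambda$, let $h^\Lambda$ have the increments of $h$ on $\Lambda$ and be locally constant elsewhere. Then $\|h^\Lambda\|\le C\|h\|$, because the Hilbert transform is bounded on $L^2(|\xi|^{2H-1}d\xi)$ when $|2H-1|<1$. Paths with $\dot h\in C_c^\infty$ are dense. Hence $h^{(-\infty,-m]}$ and $h^{[m,\infty)}$ tend to $0$ in $\mathcal H$ as $m\to\infty$.

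**(P2) Causality.** The restriction of $u$ to $(-\infty,t]$ and the increments of $\mathcal Iu$ on $(-\infty,t]$ determine each other. Indeed, $u\mapsto\frac{d}{dt}\mathcal Iu$ and its inverse are multiples of one-sided Riemann–Liouville operators [SKM].

**(P3) A bound on the norm.** If $f=\dot h$ is supported in an interval of length $\ell\ge1$, then
$$\|h\|\le C\ell\,(\|f\|_\infty+\|f\|_{p\text{-var}}).$$
For $H\le1/2$, splitting the Fourier integral at $|\xi|=1$ gives $\|h\|\le C(\|f\|_1+\|f\|_2)$. For $H>1/2$, use
$$\|h\|^2=C\iint\frac{|f(t+r)-f(t)|^2}{|r|^{2H}}\,dt\,dr,\qquad \int|f(t+r)-f(t)|^2dt\le\min\big(|r|\,\|f\|^2_{2\text{-var}},\,4\|f\|_2^2\big).$$

**(P4) Variation.** We have $\|h\|_{q\text{-var};[t,t+1]}\le C\|h\|$ by [FV1]. This also holds for a slightly smaller $q$, and $|h_t-h_s|\le\|h\|\,|t-s|^H$. By interpolation, weak convergence in $\mathcal H$ implies local convergence in $q$-variation.

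### 2.2 Rough paths

We use the following standard facts [FV, Chapters 9–12 and 15]. Write $\|\mathbf x\|_\Lambda$ for the homogeneous $p$-variation norm of a geometric rough path on $\Lambda$.

The rough path $\mathbf B$ is the almost sure limit of the lifted dyadic interpolations of $B$. The lift commutes almost surely with each time shift, and $\|\mathbf B\|_{[0,1]}$ has Gaussian tails.

Let $h$ be in the local $q$-variation closure of smooth paths. This closure contains $\mathcal H$ and the continuous paths of locally bounded variation. The translation $\mathbf x\oplus h$ is jointly continuous, it satisfies $(\mathbf x\oplus h)\oplus g=\mathbf x\oplus(h+g)$, and
$$\|\mathbf x\oplus h\|_\Lambda\le C(\|\mathbf x\|_\Lambda+\|h\|_{q\text{-var};\Lambda}).\tag{2}$$
Almost surely, the lift of $B+h$ is $\mathbf B\oplus h$ for all such $h$ at once. We identify $h$ with $\mathbf 0\oplus h$.

A *solution driven by $\mathbf x$* means a solution of $d\varphi=b(\varphi)dt+\sigma(\varphi)d\mathbf x$. Solutions form a flow of diffeomorphisms $\Psi_t$. For $t\in[0,1]$, and uniformly for bounded $x$ and bounded $\|\mathbf x\|_{[0,1]}$:

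- $\Psi_t$, $\Psi_t^{-1}$ and their first two spatial derivatives are bounded;
- $\Psi_t(x)$ and $D\Psi_t(x)$ are continuous in $(x,\mathbf x)$, and their increments over $[s,t]$ are at most $C(\|\mathbf x\|_{[s,t]}+t-s)$;
- translation by $h$ with $\|h\|_{q\text{-var}}\le1$ changes $\Psi_t(x)$ by at most $C\|h\|_{q\text{-var}}$.

The unbounded drift is handled by localisation and the estimate
$$|\varphi_t|\le e^{-ct}|\varphi_0|+C\big(1+\|\mathbf x\|_{[0,1]}^p\big),\qquad 0\le t\le1.\tag{3}$$
To prove it, split $[0,1]$ into at most $1+(\|\mathbf x\|_{[0,1]}/\eta)^p$ intervals on which $\mathbf x$ has norm at most $\eta$. On each, write $\varphi=\psi(y)$, where $\psi$ is the driftless flow. This flow is uniformly $C\eta$-close to the identity in $C^1$, so
$$\dot y=D\psi(y)^{-1}b(\psi(y))=b(y)+O(\eta)(1+|y|).$$
For a small fixed $\eta$, (A1) gives $|\varphi_t|\le e^{-c(t-s)}|\varphi_s|+C$ on each interval, and (3) follows. The same decomposition excludes explosion in backward time.

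We call $\mathbf x$ **$\eta$-small on $\Lambda$** if $\|\mathbf x\|_{[k,k+1]\cap\Lambda}\le\eta$ for all $k\in\mathbb Z$. For translations $h$ we use the same term with the $q$-variation norm.

### 2.3 Gaussian tools

Let $Z$ be a centred Gaussian process whose Cameron–Martin unit ball is $\mathcal B$. The following facts are in [Le, Bo].

**(G1)** If $\mathbb P(Z\in A)\ge\frac12$, then $Z\in A+r\mathcal B$ on an event of probability at least $1-e^{-r^2/2}$ (Borell's inequality).

**(G2)** If $F$ is an almost surely finite measurable seminorm, then $\mathbb EF(Z)$ and $\varsigma=\sup_{\mathcal B}F$ are finite, and $\mathbb P(F(Z)>\mathbb EF(Z)+r)\le e^{-r^2/2\varsigma^2}$.

**(G3)** If $A$ is symmetric, then $\mathbb P(Z\in A+h)\ge e^{-\|h\|^2/2}\,\mathbb P(Z\in A)$.

For an integer $s$ and $t\ge s$, write
$$B_t-B_s=B^s_t+Y^s_t,\qquad B^s_t=c_H\int_s^t(t-r)^{H-1/2}\,dw_r .$$
The *memory* $Y^s$ is $\mathcal F_s$-measurable and smooth on $(s,\infty)$. Its $j$-th derivative at $t$ has standard deviation $C_j(t-s)^{H-j}$. Put $\kappa=(1-H)/2$ and
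$$M_s=\int_s^{s+1}|\dot Y^s_t|\,dt+\sup_{t\ge s+1}(t-s)^\kappa\big(|\dot Y^s_t|+|\ddot Y^s_t|\big).$$
On each dyadic block, bound the supremum of a function by its mean absolute value plus its total variation. This gives $\mathbb EM_s<\infty$, so $M_s$ has Gaussian tails by (G2). Its law does not depend on $s$.

The lift $\mathbf B^s=\mathbf B\oplus(-Y^s)$ of $B^s$ is independent of $\mathcal F_s$. By (2), the norms $\|\mathbf B^s\|_{[k,k+1]}$ have Gaussian tails uniformly in $k\ge s$. The Cameron–Martin space of $B^s$ is $\mathcal IL^2(s,\infty)$. We also set $B^{-\infty}=B$.

## 3. The control problem

Fix a smooth $\chi:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$.

**Lemma 1 (steering).** *Let $|x|,|x'|,\|\mathbf x\|_{[0,1]}\le R$, and let $\Psi$ be the flow driven by $\mathbf x$. There is a path $g$ on $[0,1]$ with*
$$\|\dot g\|_\infty+\|\dot g\|_{p\text{-var}}\le C_R|x-x'|$$
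*such that the solution from $x$ driven by $\mathbf x\oplus g$ equals $\Psi_1(x')$ at time $1$. The value $\dot g_t$ depends only on $x$, $x'$ and $\mathbf x|_{[0,t]}$.*

*Proof.* Put $z_t=x+\chi(t)(x'-x)$, $Z_t=\Psi_t(z_t)$ and $\dot g_t=\sigma^+(Z_t)D\Psi_t(z_t)\dot z_t$. For smooth $\mathbf x$, the chain rule shows that $Z$ is driven by $\mathbf x\oplus g$. The bounds and the extension to general $\mathbf x$ follow from Section 2.2. ∎

**Lemma 2.**

(a) *For every $\gamma>0$, any two points close enough to $K_i$ can be joined, in some time $T$, by a control $h=h^{[0,T]}$ with $\|h\|\le\gamma$.*

(b) *The $V_{ij}$ are finite, $V_{ii}=0$, $V_{ik}\le V_{ij}+V_{jk}$, and $V_i(x)\le V_{ij}+V_j(x)$.*

(c) *Each $V_i$ is finite and continuous. If $K_i$ is asymptotically stable, then $V_i>0$ outside $K_i$.*

(d) *Let $(\varphi,h)$ and $(\psi,g)$ be trajectories from $K_i$. There are trajectories $(\varphi_m,h_m)$ with $\varphi_m=\varphi$ on $[-m,\infty)$ and $h_m\to h$ in $\mathcal H$, each of which coincides with a time shift of $(\psi,g)$ on a left half-line.*

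*Proof.* Any smooth curve $\varphi$ on a bounded interval is a solution for the control $\dot h=\sigma^+(\varphi)(\dot\varphi-b(\varphi))$. Extended by $\dot h=0$, this control lies in $\mathcal H$ by (P3).

(a) By (A2), some orbit segment in $K_i$ of duration $T\ge2$ starts close to the first point and ends close to the second. Correct it with $\chi$ on its first and last unit intervals so that it has the required endpoints. The resulting $\dot h$ is supported in these two intervals and is $C^1$-small on each. Apply (P3) to each piece.

(b) Orbits inside $K_i$ give $V_{ii}=0$. Straight segments show that $V_{ij}$ is finite and that $V_i$ is locally bounded. Here and below, forward continuations are bounded by (3) and (P4).

Let $(\varphi,h)$ go from $K_i$ to $K_j$, and let $(\psi,g)$ start from $K_j$. Follow $\varphi$ until time $m$, join $\varphi(m)$ to $\psi(-m)$ by (a), and then follow $\psi$. By (P1), the control is $h+g(\cdot-t_m)+o(1)$ in $\mathcal H$, with $t_m\to\infty$. Since $g(\cdot-t_m)\to0$ weakly, its squared norm tends to $\|h\|^2+\|g\|^2$. This proves both inequalities.

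(c) Take a nearly optimal trajectory for $V_i(x)$, and let $\Psi$ be its flow map from time $-1$ to time $0$. Apply Lemma 1 on $[-1,0]$ to the points $\Psi^{-1}(x)$ and $\Psi^{-1}(x')$. The new trajectory is at $x'$ at time $0$. By (P3), the control has changed by $O(|x-x'|)$, locally uniformly. So $V_i$ is locally Lipschitz.

Let $K_i$ be asymptotically stable and $x\notin K_i$. Choose $r$ and $T$ such that $\Phi_T$ maps the closed $r$-neighbourhood of $K_i$ into the $r/2$-neighbourhood, with orbits staying a positive distance from $x$. By (P4), for small $\|h\|$, controlled solutions starting in the $r$-neighbourhood at any time are back in it after time $T$ and avoid $x$ meanwhile. Hence $V_i(x)>0$.

(d) Follow a time shift of $\psi$ up to the point $\psi(-m)$. Join this point to $\varphi(-m)$ by (a), arriving at time $-m$, and then follow $\varphi$. By (P1), $h_m\to h$. ∎

Write $K=\bigcup_iK_i$.

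**Lemma 3.** *For all $R,\delta>0$ there are $\eta,C>0$ with the following property. Let $\varphi$ be a solution driven by $\mathbf z\oplus\mathcal Iu$ on an interval $\Lambda$ of any length. Assume that $|\varphi|\le R$, $\|u\|_2\le R$, and $\mathbf z$ is $\eta$-small on $\Lambda$. Then $\varphi$ stays within distance $\delta$ of $K$ on all but at most $C$ of the intervals $[k,k+1]\subset\Lambda$, $k\in\mathbb Z$.*

*Proof.* Since $K$ is invariant, there is $\delta'>0$ such that a solution starting within $\delta'$ of $K$ stays within $\delta$ of $K$ for unit time, provided its driver is small enough. Let
$$Z=\{x:|x|\le R,\ \operatorname{dist}(x,K)\ge\delta'\}.$$
There is $\theta>0$ such that no $\theta$-chain has its two endpoints in $Z$ and within $\theta$ of each other. Otherwise, letting $\theta\to0$, a limit of such endpoints would be a chain recurrent point in $Z$. As $Z$ is compact, every $\theta$-chain therefore has a bounded number of terms in $Z$.

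Choose $\eta$ so small that, whenever $\mathbf z$ and $\mathcal Iu$ are both $\eta$-small on $[k,k+1]$, the driver is small enough in the sense above and $|\varphi(k+1)-\Phi_1\varphi(k)|\le\theta$. Call $k$ exceptional if $\mathcal Iu$ is not $\eta$-small on $[k,k+1]$.

By Cauchy–Schwarz, the part of $u$ before time $k-L$ contributes at most $CRL^{H-1}$ to the total variation of $\mathcal Iu$ on $[k,k+1]$. Fix $L$ so that this is less than $\eta/2$. By (P2) and (P4), an exceptional $k$ satisfies $\|u\|_{L^2[k-L,k+1]}\ge\eta/(2C)$. So the number of exceptional $k$ is bounded.

Between exceptional indices, $(\varphi(k))$ is a $\theta$-chain. Hence the number of $k$ with $\varphi(k)\in Z$ is also bounded. For every other $k$, the path stays within $\delta$ of $K$ on $[k,k+1]$. ∎

Taking $\mathbf z=\mathbf0$ and $\delta$ arbitrarily small shows that every trajectory goes from some $K_i$ to some $K_j$.

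From now on, $O_i$ is the closed $\delta$-neighbourhood of $K_i$. Here $\delta$ is any fixed number small enough that these sets are disjoint.

**Lemma 4 (stability of costs over unbounded times).** *Let $\varphi_\nu$ be solutions on $[0,t_\nu]$ driven by $\mathbf z_\nu\oplus\mathcal Iu_\nu$, with $\sup|\varphi_\nu|$ and $\|u_\nu\|_2$ bounded. Assume that $\mathbf z_\nu$ is $\eta_\nu$-small with $\eta_\nu\to0$. Assume also that $\varphi_\nu([0,S_\nu])\subset O_i$, where $t_\nu\ge S_\nu\to\infty$. Put*
$$E=\liminf_\nu\tfrac12\|u_\nu\|^2_{L^2[0,t_\nu]}.$$

(a) *If $\varphi_\nu(t_\nu)\to x$, then $E\ge V_i(x)$.*

(b) *If $\varphi_\nu([t_\nu-S_\nu,t_\nu])\subset O_j$, then $E\ge V_{ij}$.*

*Proof.* Pass to a subsequence realising the lower limit. We pass to further subsequences without comment. By (P2) we may assume that $u_\nu=0$ after $t_\nu$.

Mark the times at which $\varphi_\nu\notin\bigcup_kO_k$. In case (a), also mark $t_\nu$. By Lemma 3, the marked times are covered by a bounded number of unit intervals. So there are a fixed $m$ and marked times $s^1_\nu<\dots<s^m_\nu$ such that:

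- $s_\nu^1\to\infty$ and $s^{l+1}_\nu-s^l_\nu\to\infty$;
- every marked time is within a bounded distance of some $s^l_\nu$;
- $s^m_\nu=t_\nu$ in case (a), and $t_\nu-s^m_\nu\to\infty$ in case (b).

If $m=0$, we are in case (b) with $i=j$, and there is nothing to prove. Otherwise, between the clusters of marked times around $s_\nu^l$ and $s_\nu^{l+1}$, the path stays in a single set $O_{i_l}$. We may take $i_l$ independent of $\nu$. Before the first cluster the label is $i_0=i$. In case (b), after the last cluster it is $i_m=j$.

We may assume that $u_\nu(s^l_\nu+\cdot)\to u^l$ weakly, and that $\varphi_\nu(s^l_\nu-k)$ converges for each $k\in\mathbb N$. By (P4), the shifted drivers converge locally to $\mathcal Iu^l$. Hence $\varphi_\nu(s_\nu^l+\cdot)$ converges locally uniformly to a bounded solution $\varphi^l$ driven by $\mathcal Iu^l$. In case (a), the last limit is defined on $(-\infty,0]$, and we continue it forward.

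The trajectory $\varphi^l$ lies in $O_{i_{l-1}}$ for all sufficiently negative times, so it starts from $K_{i_{l-1}}$. Likewise it ends at $K_{i_l}$. The exception is the last trajectory in case (a), for which $\varphi^m(0)=x$ instead.

Weak lower semicontinuity on disjoint windows around the times $s^l_\nu$ gives $\sum_l\frac12\|u^l\|_2^2\le E$. Lemma 2(b) completes the proof. ∎

## 4. Proof of Theorem 1

Let $\Xi$ be the space of triples $\omega=(\varphi,\mathsf w,\mathbf x)$ on $\mathbb R$, where $\mathsf w$ is a continuous $\mathbb R^d$-valued path, $\mathbf x$ is a geometric rough path, and $\varphi$ is a solution driven by $\mathbf x$. With the local topologies, $\Xi$ is Polish. The law $\mu_\varepsilon$ of $(X^\varepsilon,\varepsilon w,\varepsilon\mathbf B)$ is invariant under the shifts $\vartheta_t$. We identify a trajectory $(\varphi,\mathcal Iu)$ with $(\varphi,\int u,\mathcal Iu)\in\Xi$.

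**Step 1: a subsequential LDP.** The set $\mathcal C_r=\{(\int u,\mathcal Iu):\|u\|_2\le r\}$ is compact by (P4). Any neighbourhood of $\mathcal C_r$ contains all translates by $\mathcal C_r$ of some neighbourhood of the origin. By (G1), for small $\varepsilon$, the pair $(\varepsilon w,\varepsilon\mathbf B)$ lies outside a given neighbourhood of $\mathcal C_r$ with probability at most $e^{-r^2/2\varepsilon^2}$. So this pair is exponentially tight along any sequence $\varepsilon\to0$.

Iterate (3) and use that $e^{-ck}X^\varepsilon_{-k}\to0$ in probability, by stationarity. This gives
$$|X^\varepsilon_0|\le C\sum_{j\ge0}e^{-cj}\big(1+\|\varepsilon\mathbf B\|^p_{[-j-1,-j]}\big).$$
For $r\ge1$, the probability that the $j$-th norm exceeds $r(1+j)$ for some $j$ is at most $Ce^{-cr^2/\varepsilon^2}$. Hence $X_0^\varepsilon$, and so each $X^\varepsilon_{-k}$, is exponentially tight.

A point of $\Xi$ is determined continuously by $(\mathsf w,\mathbf x)$ and $(\varphi(-k))_{k\in\mathbb N}$. Thus $\mu_\varepsilon$ is exponentially tight along sequences. Every sequence $\varepsilon\to0$ therefore has a subsequence along which an LDP holds with some good rate function $J$ [DZ, Lemma 4.1.23]. It suffices to identify $J$.

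The function $J$ is shift invariant. If $J(\omega)<\infty$, the bound from (G1) shows that the noise of $\omega$ lies in some $\mathcal C_r$. Also, all shifts of $\omega$ lie in one compact sublevel set, so $\varphi$ is bounded. Hence $J$ is finite only on trajectories, and $\sup|\varphi|$ and $\|h\|$ are bounded on each sublevel set.

On trajectories, put $\Delta=J-\frac12\|h\|^2$, with values in $(-\infty,\infty]$.

**Step 2: trajectories that agree on some $(-\infty,t]$ have the same $\Delta$.** For $v\in L^2(t,\infty)$, define $\Theta_v:\Xi\to\Xi$ as follows. Translate the noise by $(\int v,\mathcal Iv)$, keep $\varphi$ on $(-\infty,t]$, and solve the equation afterwards. This is a homeomorphism with inverse $\Theta_{-v}$.

First let $v\in C_c^\infty(t,\infty)$. The increments of $w$ after $t$ are independent of the past. By the Cameron–Martin theorem, the image of $\mu_\varepsilon$ under $\Theta_v$ has density
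$$\exp\Big(\varepsilon^{-2}\Big[-\int\dot v\cdot\mathsf w\,ds-\tfrac12\|v\|_2^2\Big]\Big)$$
with respect to $\mu_\varepsilon$. The bracket is continuous on $\Xi$. Applying the LDP to shrinking neighbourhoods of $\Theta_v\omega$, where $\omega=(\varphi,\mathcal Iu)$, gives
$$J(\Theta_v\omega)=J(\omega)+\langle u,v\rangle+\tfrac12\|v\|^2_2 .$$
That is, $\Delta(\Theta_v\omega)=\Delta(\omega)$.

For general $v\in L^2(t,\infty)$, approximation and lower semicontinuity of $J$ give $\Delta(\Theta_v\omega)\le\Delta(\omega)$. Using $-v$ gives equality. By (P2), two trajectories that agree on $(-\infty,t]$ differ by such a map.

**Step 3: $\Delta$ depends only on the starting set.** With the notation of Lemma 2(d), Step 2 and shift invariance give $\Delta(\varphi_m,h_m)=\Delta(\psi,g)$. Lower semicontinuity yields $\Delta(\varphi,h)\le\Delta(\psi,g)$, and symmetry gives equality.

So there are constants $A_i\in[0,\infty]$ such that $J=A_i+\frac12\|h\|^2$ on trajectories from $K_i$. Since $\inf J=0$, we have $\min_iA_i=0$.

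Let $\omega$ go from $K_i$ to $K_j$, with $J(\omega)<\infty$. A limit point of $\vartheta_t\omega$ as $t\to\infty$ is a trajectory inside $K_j$ with rate at most $J(\omega)$. Therefore
$$A_j\le A_i+V_{ij}.\tag{4}$$
In particular, all $A_i$ are finite.

**Step 4: $A_i=W_i$.** Fix $\gamma\in(0,1)$. For integers $S$ and $k$, consider the closed sets
$$U_i(k)=\{\omega:\varphi([k-S,k])\subset O_i\}.$$
We claim that, for $S$ large enough,
$$J\ge A_i+V_{ij}-\gamma\quad\text{on }U_i(0)\cap U_j(m),\quad\text{for all }i,j\text{ and }m\ge0.\tag{5}$$
Otherwise there are counterexamples $(\varphi_\nu,\mathcal Iu_\nu)$ with parameters $S_\nu\to\infty$ and $m_\nu$. We may take $i,j$ fixed and all of them starting from the same $K_l$. Choose $r_\nu<-3S_\nu$ such that $\varphi_\nu([r_\nu,r_\nu+S_\nu])\subset O_l$. Apply Lemma 4(b) on $[r_\nu,-S_\nu/2]$ and on $[-S_\nu/2,m_\nu]$. Together with (4), this gives
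$$\liminf_\nu J(\varphi_\nu,\mathcal Iu_\nu)\ge A_l+V_{li}+V_{ij}\ge A_i+V_{ij},$$
a contradiction.

Fix such an $S$, and let $R=1+\max_{i,j}(A_i+V_{ij})$. By Lemma 3 there is $T$ such that every trajectory with $J\le R$ has $\varphi([k-S,k])\subset\operatorname{int}O_i$ for some $i$ and some integer $k\in[-T,0]$. The subset of $\Xi$ where this fails is closed, so its measure is at most $e^{-(R-o(1))/\varepsilon^2}$.

Define a label $\xi(\omega)$ as follows. Take the largest integer $k\in[-T,0]$ such that $\omega\in U_i(k)$ for some $i$, and set $\xi=i$. If there is none, set $\xi=1$.

Choose an integer $M>T$ so large that, for all $i,j$, the interior of $U_i(0)\cap U_j(M)$ contains a trajectory from $K_i$ to $K_j$ with $\frac12\|h\|^2\le V_{ij}+\gamma$. Put
$$a_{ij}=\mu_\varepsilon(\xi=i,\ \xi\circ\vartheta_M=j).$$
The event here contains $U_i(0)\cap U_j(M)$. Apart from the exceptional set above and its shift, it is covered by finitely many sets $U_i(k)\cap U_j(k')$ with $k\le k'$. By (5) and the LDP, for small $\varepsilon$ in the subsequence,
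$$|\varepsilon^2\log a_{ij}+A_i+V_{ij}|\le2\gamma .$$

By stationarity, $\sum_ja_{ij}=\sum_ja_{ji}=:\pi_i$. So $\pi$ is the stationary law of the positive stochastic matrix $p_{ij}=a_{ij}/\pi_i$. This uses no Markov property of the labels. The Markov chain tree theorem [FW, Chapter 6, Lemma 3.1] gives
$$\pi_i\ \propto\ \sum_{g\in\mathcal T_i}\ \prod_{(k\to l)\in g}p_{kl}.$$
Since $V_{ii}=0$, we have $|\varepsilon^2\log\pi_i+A_i|\le3\gamma$ and $|\varepsilon^2\log p_{ij}+V_{ij}|\le5\gamma$ for small $\varepsilon$. Hence $|A_i-W_i|\le C_N\gamma$, and $\gamma$ was arbitrary.

The rate function is thus the same along every subsequence, so the full LDP holds on $\Xi$. The contraction principle gives both statements of Theorem 1. ∎

## 5. Proof of Theorem 2

Lemma 2(c) gives $0<V_D<\infty$. Take $\delta$ so small that $O_1\subset D$.

Given $S\ge1$, a **rest** of a path is a time interval of length $S$ spent in $O_1$. A path **escapes through $F\subset\partial D$ during $\Lambda$** if, within $\Lambda$, it has a rest and then stays in $\overline D$ until it hits $F$. A probability is **negligible** if it is $O(e^{-R/\varepsilon^2})$ for every $R$, uniformly in the time indices involved.

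**Lemma 5 (long windows).** *Let $F\subset\partial D$ be closed and $0<c<\min_FV_1$. There are $S,\eta,\beta>0$ such that the following holds for small $\varepsilon$. Let $s\in\mathbb Z\cup\{-\infty\}$, and let $\Lambda\subset[s,\infty)$ be an interval of length at most $e^{\beta/\varepsilon^2}$. There is a $B^s$-measurable event of probability at least $1-e^{-c/\varepsilon^2}$ on which no solution driven by $\varepsilon\mathbf B^s\oplus y$, with $y$ $\eta$-small on $\Lambda$, escapes through $F$ during $\Lambda$.*

*Proof.* There are $S$ and $\eta'$ such that no solution driven by $\mathbf z\oplus h$, with $\mathbf z$ $\eta'$-small and $\frac12\|h\|^2\le c$, escapes through $F$. Otherwise, letting $S\to\infty$ and $\eta'\to0$, Lemma 4(a) would give $c\ge\min_FV_1$. By (2), choose $\eta$ so that the translate of an $\eta$-small rough path by an $\eta$-small path is $\eta'$-small.

If $\beta$ is small, the Gaussian tails and a union bound show that $\varepsilon\mathbf B^s$ is $\eta$-small on $\Lambda$ with probability at least $\frac12$. Apply (G1) with $r=\sqrt{2c}/\varepsilon$. With probability at least $1-e^{-c/\varepsilon^2}$, we have $\varepsilon\mathbf B^s=\mathbf z\oplus h$, where $\mathbf z$ is $\eta$-small on $\Lambda$ and $\frac12\|h\|^2\le c$. The driver is then $(\mathbf z\oplus y)\oplus h$, which allows no escape. ∎

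For bounds in the other direction, we consider two possible *goals* for a path:

- **(E)** leave $\overline D$;
- **(R)** leave $\overline D$, or spend a time interval of length $S$ in $\operatorname{int}O_1$.

On any bounded time interval, both are open conditions.

**Lemma 6 (repeated trials).** *Fix a goal and $c>0$. Suppose that for each $z\in\overline D$ there is $v\in L^2(0,\infty)$ with $\frac12\|v\|_2^2<c$ such that the solution from $z$ driven by $\mathcal Iv$ achieves the goal. Then there are $T\in\mathbb N$ and $c'>0$ such that, for small $\varepsilon$ and all integers $k\ge0$ and $m\ge1$,*
$$\mathbb P\big(\tau>k+mT,\ X\text{ misses the goal in }[k,k+mT]\big)\le\exp\big(-\tfrac m2e^{-c/\varepsilon^2}\big)+\exp\big(-c'm^{1-H}/\varepsilon^2\big).$$

*Proof.* By openness, continuity and compactness, finitely many controls $v$ suffice, and there are common $T\in\mathbb N$ and $\eta>0$ with the following property. For each $z\in\overline D$, one of these controls achieves the goal within time $T$ for every driver $\mathbf z\oplus y\oplus\mathcal Iv$ with $\mathbf z$ and $y$ $\eta$-small on $[0,T]$.

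Put $t_j=k+jT$, and let $F_j$ be the total variation of $Y^{t_j}$ on $[t_j,t_{j+1}]$. Let
$$Q_j=\{X_{t_j}\in\overline D,\ \varepsilon F_j\le\eta\}\in\mathcal F_{t_j}.$$
The event that $\varepsilon\mathbf B^{t_j}$ is $\eta$-small on $[t_j,t_{j+1}]$ is symmetric and has probability at least $\frac12$. By (G3), on $Q_j$ the conditional probability given $\mathcal F_{t_j}$ of achieving the goal in $[t_j,t_{j+1}]$ is at least $p_\varepsilon=e^{-c/\varepsilon^2}$. Hence
$$\prod_{j<m}\mathbf 1_{\{\text{trial }j\text{ fails}\}}\,(1-p_\varepsilon)^{-\mathbf 1_{Q_j}}$$
is a supermartingale in $m$. So the probability that all $m$ trials fail while at least $m/2$ of the events $Q_j$ occur is at most $e^{-mp_\varepsilon/2}$.

If $\tau>k+mT$ and fewer than $m/2$ of the $Q_j$ occur, then $\bar F=m^{-1}\sum_{j<m}F_j$ exceeds $\eta/(2\varepsilon)$. The variable $\bar F$ is a seminorm of $w$, and its mean does not depend on $m$ or $k$. Evaluated at $w=\int u$, it satisfies
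$$\bar F\le\frac1m\sum_{j<m}\int f(t_j-r)\,|u(r)|\,dr,\qquad f(r)=c_H\big|(T+r)^{H-1/2}-r^{H-1/2}\big|\,\mathbf 1_{r>0}.$$
Since $\|f\mathbf 1_{[r,\infty)}\|_2\le C(1+r)^{H-1}$, the constant in (G2) satisfies
$$\varsigma^2\le\frac1{m^2}\sum_{i,j<m}\langle f(t_i-\cdot),f(t_j-\cdot)\rangle\le\frac C{m^2}\sum_{i,j<m}(1+|i-j|)^{H-1}\le Cm^{H-1}.$$
Now (G2) gives the second term. ∎

We apply Lemma 6 twice. By (D), Lemma 1 and (P3), any $z\in\overline D$ can be steered at arbitrarily small cost onto an orbit that leaves $\overline D$ or converges to $K_1$. By (P2), the control is $\mathcal Iv$ with $v\in L^2(0,\infty)$. So the hypothesis of Lemma 6 holds for goal (R) with every $c>0$. Taking $c=\beta/2$, we find that for all $S,\beta>0$ and all integers $\ell\ge e^{\beta/\varepsilon^2}$,
$$\mathbb P\big(\tau>k+\ell,\ X\text{ has no rest in }[k,k+\ell]\big)\quad\text{is negligible.}\tag{6}$$

**Upper bound.** Let $c>V_D$. Since $V_1$ is continuous and $\partial D=\partial\overline D$, some trajectory $(\varphi,h)$ from $K_1$ leaves $\overline D$ and has $\frac12\|h\|^2<c$. By Lemma 2(a), an orbit converging to $K_1$ can be joined to $\varphi(-m)$ at a cost tending to $0$ as $m\to\infty$. It can then follow $\varphi$, using a shift of $h^{[-m,\infty)}$. By (P1), the hypothesis of Lemma 6 holds for goal (E) with this $c$. Hence
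$$\mathbb P(\tau>mT)\le\exp\big(-\tfrac m2e^{-c/\varepsilon^2}\big)+\exp\big(-c'm^{1-H}/\varepsilon^2\big).$$
Summing over $m$, and using that $c>V_D$ is arbitrary, we obtain
$$\limsup_{\varepsilon\to0}\varepsilon^2\log\mathbb E\tau\le V_D,\qquad \mathbb E\big(\tau-e^{c/\varepsilon^2}\big)_+\to0\quad\text{for every }c>V_D.\tag{7}$$
By Markov's inequality, $\mathbb P(\tau>e^{c/\varepsilon^2})\to0$ for every $c>V_D$.

**Lower bound and exit location.** Let $F\subset\partial D$ be closed and $0<c_1<c<\min_FV_1$. Take $S$ and $\beta$ from Lemma 5, and put $\ell=\lfloor e^{\beta/\varepsilon^2}/2\rfloor$. With probability tending to $1$, both of the following hold.

- $X$ has a rest before $\tau$, because it follows the orbit of $x$ on bounded time intervals.
- Every window $[k,k+\ell]$ with integer $0\le k\le e^{c_1/\varepsilon^2}$ and $k+\ell<\tau$ contains a rest, by (6).

Suppose also that $\tau\le e^{c_1/\varepsilon^2}$ and $X_\tau\in F$. Then $X$ escapes through $F$ during $[k,k+2\ell]$, where $k=0$ if $\tau\le2\ell$ and $k=\lceil\tau\rceil-1-\ell$ otherwise. Lemma 5 with $s=-\infty$ and $y=0$ gives
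$$\mathbb P\big(\tau\le e^{c_1/\varepsilon^2},\ X_\tau\in F\big)\le o(1)+\big(1+e^{c_1/\varepsilon^2}\big)e^{-c/\varepsilon^2}\to0 .$$
The choice $F=\partial D$ gives the lower bounds on $\tau$ and $\mathbb E\tau$. If $\min_FV_1>V_D$, choosing $c_1>V_D$ and using the upper bound gives $\mathbb P(X_\tau\in F)\to0$. ∎

## 6. Proof of Theorem 3

We show that the exit rate is asymptotically constant in time, up to a factor $1+o(1)$. To do so, we compare $X$ with a solution whose memory has been erased.

**Step 1: constants.** Choose a Euclidean norm $|\cdot|_*$ in which $e^{tDb(a)}$ is a strict contraction for $t>0$. By continuity, there are a closed $|\cdot|_*$-ball $O\subset D$ centred at $a$ and numbers $\theta,\rho>0$ with the following property. For every driver with $\|\mathbf x\|_{[0,1]}\le\rho$, the time-one map sends $O$ into $O$ and is $(1-\theta)$-Lipschitz there, and solutions from $O$ stay in $D$ during $[0,1]$.

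Take $\delta$ so small that $O_1\subset O$. By (2), choose $\rho'\le\min(\rho,1)$ so that the translate of a $\rho'$-small rough path by a $\rho'$-small path is $\rho$-small.

The Gaussian tails give $\gamma\in(0,V_D)$ such that, for small $\varepsilon$ and all integers $j\ge k$, each of the events
$$\{\varepsilon M_k>\rho'\},\qquad\{\|\varepsilon\mathbf B\|_{[j,j+1]}>\rho\},\qquad\{\|\varepsilon\mathbf B^k\|_{[j,j+1]}\ge\rho'\}$$
has probability at most $e^{-5\gamma/\varepsilon^2}$. Next take $S,\eta,\beta$ from Lemma 5, with $F=\partial D$ and $c=V_D-\gamma$. Finally put
$$\ell=\lceil e^{\beta'/\varepsilon^2}\rceil,\qquad L=\lceil\ell^{3/\kappa}\rceil,\qquad L'=L+2\ell,$$
where $\beta'\in(0,\beta)$ is so small that $L'\le e^{\gamma/\varepsilon^2}$ for small $\varepsilon$.

**Step 2: events.** Fix an integer $k\ge\ell$ and put $s=k+L$. All estimates below are uniform in $k$. Define
$$G=\{\tau>k,\ X_k\in O,\ \varepsilon M_k\le\rho'\}\in\mathcal F_k,$$
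$$A=G\cap\{\|\varepsilon\mathbf B^k\|_{[j,j+1]}<\rho'\text{ for }k\le j<s\}\in\mathcal F_s .$$
By Step 1, $A\subset\{\tau>s\}$. If $X$ has a rest in $[k-\ell,k]$ and $\varepsilon\mathbf B$ is $\rho$-small there, then $X_k\in O$. So (6) and a union bound give
$$\mathbb P(\{\tau>k\}\setminus A)\le e^{-3\gamma/\varepsilon^2}.\tag{8}$$

Let $X^\circ$ be the solution started from $a$ at time $k$ and driven by $\varepsilon\mathbf B^k$. For $Z\in\{X,X^\circ\}$, let $E(Z)$ be the event that:

- $Z$ stays in $D$ on $[s,s+2\ell-1]$;
- $Z$ has a rest in $[s+\ell,s+2\ell-1]$;
- $Z$ hits $\partial D$ in $(s+2\ell-1,s+2\ell]$.

The event $E(X^\circ)$ is independent of $\mathcal F_k$, and $\lambda:=\mathbb P(E(X^\circ))$ does not depend on $k$.

After time $s$, both processes are driven by $\varepsilon\mathbf B^s\oplus y$, with $y=\varepsilon Y^s$ or $y=\varepsilon(Y^s-Y^k)$. These paths are $\eta$-small on $[s+\ell,s+2\ell]$ unless $\varepsilon(M_s+M_k)>\eta\ell^\kappa$, and that event has negligible probability. The event in Lemma 5 is independent of $\mathcal F_s$. Hence, for every $A'\in\mathcal F_s$,
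$$\mathbb P(A'\cap E(Z))\le\mathbb P(A')\,e^{-(V_D-\gamma)/\varepsilon^2}+\text{negligible}.\tag{9}$$
In particular, $\lambda\le2e^{-(V_D-\gamma)/\varepsilon^2}$.

**Step 3: coupling.** We claim that
$$\begin{aligned}\mathbb P(A\cap E(X))&\le e^\varepsilon\,\mathbb P(G\cap E(X^\circ))+\text{negligible},\\ \mathbb P(A\cap E(X^\circ))&\le e^\varepsilon\,\mathbb P(G\cap E(X))+\text{negligible}.\end{aligned}\tag{10}$$

Define a stopping time $\zeta$ as follows. Off $G$, put $\zeta=k$. On $G$, let $\zeta$ be the first $t\le s$ such that $\|\varepsilon\mathbf B^k\|_{[j,t]}\ge\rho'$ for an integer $j\ge k$ with $j<t\le j+1$. If there is no such $t$, put $\zeta=\infty$. Then $A=\{\zeta=\infty\}$.

On $\{\zeta>s-1\}$, both processes lie in $O$ at the integer times $k,\dots,s-1$. Their drivers differ by the translation $\varepsilon Y^k$. So, for $k\le j<s-1$,
$$|X_{j+1}-X^\circ_{j+1}|_*\le(1-\theta)|X_j-X_j^\circ|_*+C(1+j-k)^{-\kappa}.$$
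It follows that $|X_{s-1}-X^\circ_{s-1}|\le CL^{-\kappa}$.

Let $g$ be given by Lemma 1 on $[s-1,s]$, with $\mathbf x=\varepsilon\mathbf B$, $x=X^\circ_{s-1}$ and $x'=X_{s-1}$. Define an adapted control by
$$\dot h_t=\mathbf 1_{\{t<\zeta\}}\Big(\dot g_t\,\mathbf 1_{[s-1,s]}(t)+\varepsilon\dot Y^k_t\,\mathbf 1_{[s-1,s+2\ell]}(t)\Big).$$
On $A$, the solution from $a$ at time $k$ driven by $\varepsilon\mathbf B^k\oplus h$ equals $X^\circ$ until time $s-1$. It reaches $X_s$ at time $s$, and it equals $X$ on $[s,s+2\ell]$.

Apply Lemma 1 to the driver stopped at $\zeta$, and use the bound $\varepsilon M_k\le\rho'$ on $G$. Together with (P3), this gives the deterministic estimate
$$\|h\|\le C\ell^2L^{-\kappa}\le C/\ell\le\varepsilon^4 .$$
By (P2), $v=\mathcal I^{-1}h$ is adapted and vanishes before $s-1$. By Girsanov's theorem, $w'=w+\varepsilon^{-1}\int v$ is a Brownian motion under
$$d\mathbb Q=\exp\Big(-\varepsilon^{-1}\!\int v\,dw-\tfrac12\varepsilon^{-2}\|v\|_2^2\Big)\,d\mathbb P .$$
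The martingale in the exponent has quadratic variation at most $\varepsilon^6$. The exponential martingale inequality gives
$$\mathbb P\big(d\mathbb Q/d\mathbb P<e^{-\varepsilon}\big)\le e^{-1/(8\varepsilon^4)},$$
which is negligible.

Replacing $w$ by $w'$ leaves $G$ unchanged and replaces $\varepsilon\mathbf B^k$ by $\varepsilon\mathbf B^k\oplus h$. So on $A\cap E(X)$, the event $G\cap E(X^\circ)$ computed from $w'$ occurs. Hence $\mathbb Q(A\cap E(X))\le\mathbb P(G\cap E(X^\circ))$, and the first inequality in (10) follows.

For the second, apply Lemma 1 with $\mathbf x=\varepsilon\mathbf B^k$, $x=X_{s-1}$ and $x'=X^\circ_{s-1}$, and replace $\dot Y^k$ by $-\dot Y^k$ in the definition of $h$. On $A$, the process $X$ computed from $w'$ then equals $X^\circ$ on $[s,s+2\ell]$. The rest of the argument is the same.

**Step 4: the renewal equation.** Put $r_\varepsilon=e^{-(V_D+2\gamma)/\varepsilon^2}$. By (8) and (9), replacing $A$ by $G$ or by $\{\tau>s\}$ changes $\mathbb P(A\cap E(Z))$ by $O(r_\varepsilon)$. By (6), the events $\{\tau>s\}\cap E(X)$ and $\{k+L'-1<\tau\le k+L'\}$ differ by an event of negligible probability. Also,
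$$\mathbb P(G\cap E(X^\circ))=\lambda\,\mathbb P(G)=\lambda\,\mathbb P(\tau>k)+O(r_\varepsilon).$$
Therefore (10) gives, uniformly in $k\ge\ell$,
$$\mathbb P(k+L'-1<\tau\le k+L')=(1+O(\varepsilon))\,\lambda\,\mathbb P(\tau>k)+O(r_\varepsilon).$$

Since $\gamma<V_D$, Theorem 2 gives $\mathbb P(\tau\le\ell+L')\to0$ and $\ell+L'=o(\mathbb E\tau)$. Let $m^*=\lceil e^{(V_D+\gamma)/\varepsilon^2}\rceil$, so that $m^*r_\varepsilon\to0$. Summing over $k$, we obtain, uniformly in $\ell\le m\le m^*$,
$$\mathbb P(\tau\le m+L'-1)=(1+O(\varepsilon))\,\lambda\sum_{k=\ell}^{m-1}\mathbb P(\tau>k)+o(1).\tag{11}$$

Take $m=m^*$. The left side tends to $1$, and by (7) the sum is $(1+o(1))\,\mathbb E\tau$. Hence $\lambda\,\mathbb E\tau\to1$.

Now put $\Gamma_\varepsilon(t)=\mathbb P(\tau>t\,\mathbb E\tau)$. Use (11) with $m+L'-1$ equal to each of the two integers nearest to $t\,\mathbb E\tau$. By monotonicity,
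$$1-\Gamma_\varepsilon(t)=\int_0^t\Gamma_\varepsilon(r)\,dr+o(1)$$
uniformly for bounded $t$. When $t\,\mathbb E\tau\le\ell+L'$, both sides are $o(1)$, so the relation holds there too. Gronwall's lemma gives $\Gamma_\varepsilon(t)\to e^{-t}$. ∎

## 7. Two effects of memory

### 7.1 The classical quasipotential can be wrong

For $H=1/2$, the barrier is the infimum, over all horizons, of the finite-horizon rate function among paths from the equilibrium to $\partial D$. For every $H<1/2$, this recipe fails in the simplest example.

Take $n=d=1$, $b(x)=-x$, $\sigma=1$ and $D=(-1,1)$. Let $Z$ be the stationary solution for $\varepsilon=1$, with covariance function $\varrho$. By [CKM], $\varrho(0)=\Gamma(2H+1)/2$ and $\varrho(t)\sim H(2H-1)t^{2H-2}$ as $t\to\infty$.

On trajectories, $\varphi(0)=\int_{-\infty}^0e^s\,dh_s$ is a linear functional of $h$ with squared norm $\varrho(0)$. Hence
$$V_D=\frac1{2\varrho(0)}=\frac1{\Gamma(2H+1)}.$$
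The finite-horizon cost of going from $0$ to $1$ in time $t$ is $1/(2v_t)$, where
$$v_t=\operatorname{Var}(Z_t-e^{-t}Z_0)=\varrho(0)(1+e^{-2t})-2e^{-t}\varrho(t).$$
For $H<1/2$ and large $t$, we have $\varrho(t)<0$, so $v_t>\varrho(0)$. The classical recipe therefore gives a value strictly below the true exponent $V_D$.

### 7.2 Fractional noise can select the shallower well

For $b=-U'$, $\sigma=1$ and $H=1/2$, the stationary law concentrates on the global minima of $U$. This property characterises $H=1/2$.

**Corollary.** *For every $H\ne1/2$ there is a smooth double-well potential $U$ on $\mathbb R$ such that the stationary laws of $dX=-U'(X)\,dt+\varepsilon\,dB$ converge to the point mass at the strictly shallower minimum.*

*Proof.* Let $b_0$ be smooth and odd, positive on $(0,1)$ and negative on $(1,\infty)$. Take it to vanish to infinite order at $0$ and to equal $-x$ for large $|x|$. For $\alpha>0$ and $r=\sqrt{2/\alpha}$, put
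$$b(x)=b_0(x)\quad(x\le0),\qquad b(x)=\alpha r\,b_0(x/r)\quad(x\ge0),\qquad U(x)=-\int_0^xb .$$
Then $U(r)=2U(-1)<0$, so the well at $r$ is twice as deep as the well at $-1$. Assumptions (A0)–(A2) hold with $K_1=\{-1\}$, $K_2=\{0\}$ and $K_3=\{r\}$.

A trajectory from $K_1$ to $K_2$ or $K_3$ must reach $-1/2$, and until then it sees only $b_0$. By Lemma 2(c), $V_{12},V_{13}\ge c_0>0$, where $c_0$ does not depend on $\alpha$. Hence $\widetilde W_2,\widetilde W_3\ge c_0$.

Fix a trajectory $(\psi,h)$ for $b_0$ that goes from $1$ to $0$ inside $[0,1]$. Then $(r\psi(\alpha\,\cdot),\,rh(\alpha\,\cdot))$ is a trajectory for $b$ from $K_3$ to $K_2$. By self-similarity, its cost is $\frac12r^2\alpha^{2H}\|h\|^2=\alpha^{2H-1}\|h\|^2$. An uncontrolled orbit gives $V_{21}=0$. So $\widetilde W_1\le\alpha^{2H-1}\|h\|^2$.

Since $H\ne1/2$, we can choose $\alpha$ to make this smaller than $c_0$. Then $W_1=0$ and $W_2,W_3>0$. By Lemma 2(c), $W$ vanishes only at $-1$, and Theorem 1 gives the claim. ∎
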